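\documentclass[11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\newtheorem{thmint}{Theorem}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{constants}{Constants}

\newcommand{\C}{\mathcal C}
\newcommand{\s}{\mathfrak S}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\nest}{\sqsubseteq}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ad}{ad}
\newenvironment{subproof}{\smallskip\noindent\emph{Proof.}}{\hfill$\diamondsuit$\par\medskip}

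\title[Induced actions of automorphism groups]{Induced actions on hyperbolic spaces, automorphism groups, and twisted conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a hierarchically hyperbolic group is acylindrically hyperbolic, then so is its automorphism group. This answers a question of Genevois for the whole class. The main step is that, unless the group splits over a virtually cyclic subgroup, its action on its maximal hyperbolic space extends, up to quasi-isometry, to the automorphism group.

As an application, these groups have property $R_\infty$, and so does every virtually compact special group that is not virtually abelian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about actions of a group $G$ on a hyperbolic space $X$ that extend to $\Aut(G)$, at least after $X$ is replaced by a quasi-isometric space. Two problems lead to such extensions. One concerns acylindrical hyperbolicity of automorphism groups, the other concerns twisted conjugacy, and each has its own subsection below.

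Our starting point is work of Goldsborough, Hagen, Petyt and Sisto \cite{GHPS}. They proved that quasi-isometries of a well-behaved \emph{hierarchically hyperbolic group} (HHG) descend to its \emph{maximal hyperbolic space}. A group quasi-isometric to the HHG therefore quasi-acts on that space, and they promoted this quasi-action to an action with WPD elements. Automorphisms are quasi-isometries, so one would like to do the same for $\Aut(G)$. Two things go wrong when $\Out(G)$ is infinite. Automorphisms are not uniform quasi-isometries of $G$, so there is no quasi-action to begin with. Moreover, $\Inn(G)$ has infinite index in $\Aut(G)$, so the WPD property is not inherited from $G$.

Our first result says that, in the absence of splittings, the first problem disappears on passing to the hyperbolic space. Throughout, the maximal hyperbolic space is that of a structure with unbounded products, which every HHG has; see Section~\ref{sec:HHG}. Finite groups count as virtually cyclic.

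\begin{thmint}\label{thmint:descent}
Let $G$ be an acylindrically hyperbolic HHG, with maximal hyperbolic space $\C S$. If $G$ does not split over a virtually cyclic subgroup, then $\Aut(G)$ acts on a hyperbolic graph $Y$ that admits a quasi-isometry $\C S\to Y$ which is coarsely equivariant with respect to $G\to\Inn(G)$.
\end{thmint}

Theorem~\ref{thmint:descent} combines Theorem~\ref{thm:descent} with Corollary~\ref{cor:HHG}. For a hyperbolic group, its conclusion is equivalent to finiteness of $\Out(G)$. It thus extends the theorem of Paulin and Rips \cite{Pau,BF}, and the hypothesis on splittings cannot be dropped. For HHGs, however, the theorem applies to many groups with $\Out(G)$ infinite. One example is the right-angled Artin group on a pentagon with one vertex doubled, which has transvections and does not split over a cyclic group \cite{Clay}.

\subsection*{Automorphism groups of acylindrically hyperbolic groups}
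Genevois asked whether the automorphism group of a finitely generated acylindrically hyperbolic group is again acylindrically hyperbolic \cite{Gen19}. Positive answers are known for:
\begin{itemize}
\item one-ended hyperbolic groups \cite{Gen19}, and many graph products, including right-angled Artin and Coxeter groups \cite{Gen24};
\item groups with infinitely many ends, and groups that are hyperbolic relative to subgroups which are not themselves relatively hyperbolic \cite{GH};
\item certain Artin groups with a separating vertex \cite{JMS}, generalised Higman groups \cite{SV}, and strongly rigid Coxeter groups \cite{Sor}.
\end{itemize}
The case of well-behaved HHGs with $\Out(G)$ finite follows from \cite[Thm~2]{GHPS}. These results use a splitting, a relatively hyperbolic structure, or prior knowledge of the automorphisms. None of these is available for a general HHG. The following, proved in Section~\ref{sec:HHG}, settles the question for all HHGs.

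\begin{thmint}\label{thmint:aut}
Let $G$ be an acylindrically hyperbolic HHG. Then $\Aut(G)$ is acylindrically hyperbolic. Moreover, a group containing $G$ as a normal subgroup is acylindrically hyperbolic if and only if the centraliser of $G$ in it is finite.
\end{thmint}

For instance, a mapping torus $G\rtimes_\phi\mathbb Z$ is acylindrically hyperbolic exactly when $\phi$ has infinite order in $\Out(G)$. The theorem applies to all acylindrically hyperbolic cubical groups with a factor system, in particular to compact special ones \cite{BHS1}. It also applies to all Artin groups of large and hyperbolic type of rank at least three \cite{HMS,Vas}.

The proof uses hierarchical hyperbolicity only through Assumption~\ref{assumpt}. We make no claim about finitely generated groups that do not satisfy that assumption.

\subsection*{Application to twisted conjugacy}
For $\phi\in\Aut(G)$, the \emph{$\phi$--twisted conjugacy class} of $g\in G$ is $\{xg\phi(x)^{-1}:x\in G\}$. The group $G$ has \emph{property $R_\infty$} if there are infinitely many such classes for every $\phi$. It is conjectured that finitely generated, residually finite, non-amenable groups have this property; see \cite{Sor} for the history. The property is known for non-abelian right-angled Artin groups \cite{Wit}. Fournier-Facio and Wade constructed $\Aut$--invariant quasimorphisms from acylindrical actions of $\Aut(G)$ \cite{FFW}, and these were used to establish $R_\infty$ in \cite{FIMSW}. Combining this route with Theorem~\ref{thmint:aut} gives the following.

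\begin{thmint}\label{thmint:twisted}
Let $G$ be either an acylindrically hyperbolic HHG, or a virtually compact special group that is not virtually abelian. Then $G$ has a non-zero $\Aut(G)$--invariant homogeneous quasimorphism, and it has property $R_\infty$.
\end{thmint}

In particular, the conjecture holds for virtually compact special groups. Fioravanti has developed a detailed theory of automorphisms of these groups by other means \cite{Fio23,Fio25}; we do not use it.

\subsection*{Questions}
Our argument needs the hyperbolic space to be obtained by coning off finitely many subgroups. We do not know such a description in the following two cases, although in the first one automorphisms do descend, by \cite{GHPS}.

\begin{question}
Is $\Aut(G)$ acylindrically hyperbolic when $G$ is
\begin{enumerate}
\item quasi-isometric to a well-behaved acylindrically hyperbolic HHG?
\item an acylindrically hyperbolic CAT(0) group?
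\end{enumerate}
\end{question}

Theorem~\ref{thmint:twisted} says nothing about irreducible lattices in products, which leaves the following.

\begin{question}
Does every HHG that is not virtually abelian have property $R_\infty$?
\end{question}

\subsection*{Outline of paper and proofs}
Section~\ref{sec:prelim} states our assumptions and collects some facts about isometries that almost fix long geodesics.

In Section~\ref{sec:descent} we show that automorphisms descend uniformly. A Bestvina--Paulin argument, in the acylindrical form studied by Groves and Hull \cite{GrH}, bounds the displacement of a \emph{finite} generating set under all automorphisms. This is not enough, because the hyperbolic space is a Cayley graph for an infinite generating set. The key observation is that, by acylindricity, a fixed finite number of elements of an elliptic subgroup already locate its centre. This yields a quasi-action of $\Aut(G)$, which we promote to an action following the scheme of \cite[\S7]{GHPS}.

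In Section~\ref{sec:acyl} we find a WPD element. It is a product of high powers, in the spirit of the test words of \cite{AMS,Bog}, and anything that almost fixes its axis must commute with each of those powers. Groups that split are handled with a JSJ tree, as in \cite{Gen19,GH,JMS}.

Section~\ref{sec:HHG} verifies the assumptions for HHGs and proves the theorems above. The idea is that each point of $G$ sees only finitely many domains, and that all points in one factor of a product region see a common domain.

\section{Background and assumptions}\label{sec:prelim}

Hyperbolic spaces are geodesic, actions are by isometries, and splittings are non-trivial. We write $\ad_g$ for the automorphism $x\mapsto gxg^{-1}$.

\subsection{Acylindrical actions}
An action of $G$ on a hyperbolic space is \emph{acylindrical} if for each $\eps$ there are $R$ and $N$ such that any two points at distance at least $R$ are both moved a distance at most $\eps$ by at most $N$ elements of $G$. It is \emph{non-elementary} if there are two independent loxodromic elements. A group with an action having both properties is \emph{acylindrically hyperbolic}.

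A loxodromic element $g$ is \emph{WPD} if, given a basepoint $y$ and $\eps>0$, there is $k$ such that only finitely many elements move both $g^{-k}y$ and $g^ky$ by at most $\eps$. A group with a WPD element is virtually cyclic or acylindrically hyperbolic \cite[Thm~1.2]{Osin}. We use the following facts from \cite[Thm~1.1, Lem.~7.1]{Osin} and \cite[Lem.~6.5, Cor.~6.6]{DGO}.

\begin{theorem}\label{thm:osin}
Let $G$ act acylindrically on a hyperbolic space.
\begin{enumerate}
\item\label{item:trichotomy} A subgroup with unbounded orbits contains a loxodromic element, and is either virtually cyclic or non-elementary.
\item\label{item:closure} If $g$ is loxodromic, then $E(g)=\{h:h\langle g\rangle h^{-1}\cap\langle g\rangle\ne1\}$ is a virtually cyclic subgroup. For loxodromic $g$ and $h$, either $\langle g\rangle\cap\langle h\rangle\neq1$, or $g$ and $h$ are independent and $E(g)\cap E(h)$ is finite.
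\item\label{item:normal} If $G$ is non-elementary, then so is every subgroup $H$ such that $H\cap gHg^{-1}$ is infinite for all $g\in G$.
\end{enumerate}
\end{theorem}

By \eqref{item:closure}, non-elementary subgroups have finite centralisers. In particular, acylindrically hyperbolic groups have finite centre.

\subsection{Assumptions on the group action}

\begin{assumption}\label{assumpt}
The group $G$ is finitely presented, $\Sigma_0$ is a finite generating set, and $\mathcal H$ is a finite collection of subgroups. The Cayley graph $X$ of $G$ with respect to $\Sigma=\Sigma_0\cup\bigcup_{H\in\mathcal H}H$ satisfies the following.
\begin{enumerate}
\item\label{item:acyl} \emph{Acylindricity.} $X$ is hyperbolic, and $G$ acts on it acylindrically and non-elementarily.
\item\label{item:descend} \emph{Automorphisms descend.} Each $\phi\in\Aut(G)$, viewed as a map of the vertex set, is a quasi-isometry of $X$.
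\end{enumerate}
\end{assumption}

No uniformity is required in \eqref{item:descend}. That condition holds as soon as $\phi(H)$ is bounded in $X$ for all $\phi\in\Aut(G)$ and $H\in\mathcal H$, because then $\phi$ and $\phi^{-1}$ are Lipschitz. We write $|g|=d_X(1,g)$.

\subsection{Almost fixing a geodesic}
The first lemma is standard, and we recall the argument.

\begin{lemma}\label{lem:shift}
For each $\delta$ there is $c\ge\delta+1$ such that the following hold in any $\delta$--hyperbolic space.
\begin{enumerate}
\item\label{item:shift} Suppose an isometry $g$ moves both endpoints of a geodesic $\gamma$, of length $\ell$, by at most $\eps$. Then there is $\tau$, with $|\tau|\le\eps+c$, such that $d(g\gamma(t),\gamma(t+\tau))\le c$ for all $t\in[2\eps+c,\ell-2\eps-c]$. We call $\tau$ a \emph{shift} of $g$.
\item\label{item:centre} If a group $H$ has bounded orbits, then there is a point $z$ with the following property. Every $h\in H$ moves $z$ by at most $c$, and, for every $x$, it moves each $w\in[x,z]$ with $d(w,x)\ge d(x,hx)+c$ by at most $c$.
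\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{item:shift}, let $\gamma(s_0)$ be a closest point of $\gamma$ to $g\gamma(0)$, and let $r$ be the distance between them. Up to errors depending only on $\delta$, we have $s_0+r\le\eps$, and $d(g\gamma(0),\gamma(s))=r+s-s_0$ for $s\ge s_0$. For $t$ in the given range, thinness of quadrilaterals puts $g\gamma(t)$ within $2\delta$ of some $\gamma(s)$ with $s\geq s_0$. So $\tau=s_0-r$ works.

For \eqref{item:centre}, let $z$ be an approximate centre of an orbit. Every $h\in H$ moves it by at most some $c_0=c_0(\delta)$ \cite[III.$\Gamma$.3.3]{BH}. If $w\in[x,z]$ and $d(w,x)>d(x,hx)+2\delta$, then thinness of the quadrilateral $x,z,hz,hx$ puts $hw$ within $2\delta+c_0$ of some $w'\in[x,z]$. Comparing distances to $z$ gives $d(w,w')\le2\delta+2c_0$.
\end{proof}

The next lemma is a version of a familiar commutator trick; compare \cite[\S2.3]{GH}. It is important that $m$ does not depend on $\eps$, and that the length required is linear in $\eps$.

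\begin{lemma}\label{lem:commute}
Let $\Lambda$ act on a hyperbolic space, and let $\Gamma$ be a normal subgroup that acts acylindrically. There are $m\in\mathbb N$ and $\lambda>0$ such that the following holds for all $\eps\geq0$. If $h\in\Gamma$ and $u\in\Lambda$ each move both endpoints of a geodesic of length at least $\lambda(\eps+1)$ by at most $\eps$, then $u$ commutes with $h^m$.
\end{lemma}

\begin{proof}
Let $R$ and $N$ be the acylindricity constants of $\Gamma$ for $4c$. Set $m=N!$ and $\lambda=8N+6c+R$, and let $\gamma$ be the geodesic. The elements $u$ and $h^i$, for $0\le i\le N$, move the endpoints of $\gamma$ by at most $N\eps$, so they have shifts of size at most $N\eps+c$.

The shifts cancel in a commutator. Indeed, four applications of Lemma~\ref{lem:shift}.\eqref{item:shift} show that $h^iuh^{-i}u^{-1}$ moves $\gamma(t)$ by at most $4c$ whenever $\gamma(t)$ is at least $4N\eps+3c$ from both endpoints. There are two such points at distance $R$, and the $N+1$ commutators lie in $\Gamma$. Two of them therefore coincide, so $u$ commutes with $h^j$ for some $1\le j\le N$.
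\end{proof}

\section{Uniform descent of automorphisms}\label{sec:descent}

Throughout this section, $G$ and $X$ satisfy Assumption~\ref{assumpt}. Our goal is the following.

\begin{theorem}\label{thm:descent}
If $G$ does not split over a virtually cyclic subgroup, then $\Aut(G)$ has a Cayley graph $Y$ such that $\ad\colon X\to Y$ is a quasi-isometry.
\end{theorem}

\begin{constants}\quad
\begin{itemize}
\item $c$ is given by Lemma~\ref{lem:shift} for $X$.
\item $R$ and $N$ are the acylindricity constants of $G$ for $4c$.
\item $m$ and $\lambda$ are given by Lemma~\ref{lem:commute} with $\Lambda=\Gamma=G$.
\end{itemize}
\end{constants}

We enlarge $\Sigma_0$ so that it contains every finite member of $\mathcal H$, and at least $N+1$ elements of every infinite member. This does not change $\Sigma$. For $\phi\in\Aut(G)$, set
\[
D(\phi)=\min_{x\in G}\,\max_{s\in\Sigma_0}\,d_X(x,\phi(s)x).
\]
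This is unchanged when $\phi$ is post-composed with an inner automorphism.

\subsection{Bounding displacement}
We use the following form of Rips' theorem. The chain condition in it implies that the action is stable in the sense of \cite{BF}.

\begin{theorem}[{\cite[Thm~9.5]{BF}}]\label{thm:rips}
Let a finitely presented group $G$ act minimally and without a global fixed point on an $\mathbb R$--tree $T$. Suppose that the pointwise stabilisers of any decreasing sequence of non-degenerate arcs are eventually constant. Then either $T$ is a line, or $G$ splits over a subgroup $C$ that has a normal subgroup $C_0$, fixing a non-degenerate arc, with $C/C_0$ cyclic.
\end{theorem}

\begin{proposition}\label{prop:displacement}
If $D$ is unbounded on $\Aut(G)$, then $G$ splits over a virtually cyclic subgroup.
\end{proposition}

\begin{proof}
Choose $\phi_n$ with $D_n=D(\phi_n)\to\infty$. We may assume that each minimum is attained at $x=1$. Fix a non-principal ultrafilter $\omega$. The ultralimit of the pointed spaces $(X,d_X/D_n,1)$ is an $\mathbb R$--tree, on which $G$ acts by $g(x_n)=(\phi_n(g)x_n)$. Every point is moved at least $1$ by some element of $\Sigma_0$, so there is no global fixed point. Let $T$ be the minimal invariant subtree.

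\begin{claim*}
The pointwise stabiliser $G_I$ of a non-degenerate arc $I\subset T$ either has at most $N$ elements, or contains an element $g$ that is loxodromic on $X$ and satisfies $G_I\le E(g)$.
\end{claim*}

\begin{subproof}
Let $\gamma_n=[p_n,q_n]$ be geodesics of $X$ whose endpoints converge to those of $I$. Along $\omega$, the length of $\gamma_n$ is comparable to $D_n$, whereas for each $g\in G_I$ the element $\phi_n(g)$ moves $p_n$ and $q_n$ by $o(D_n)$. For $g,h\in G_I$, Lemma~\ref{lem:commute} thus shows that $\phi_n(h)$ commutes with $\phi_n(g)^m$ for some $n$. Hence $h$ commutes with $g^m$. If some $g\in G_I$ is loxodromic, this gives $G_I\le E(g)$.

Otherwise $G_I$ is bounded in $X$, by Theorem~\ref{thm:osin}.\eqref{item:trichotomy}. So is each $\phi_n(G_I)$, by Assumption~\ref{assumpt}.\eqref{item:descend}. Let $z_n$ be the point provided for $\phi_n(G_I)$ by Lemma~\ref{lem:shift}.\eqref{item:centre}, and let $F\subset G_I$ be finite. Each point in the middle third of $\gamma_n$ is within $c$ of a point of $[p_n,z_n]$ or $[q_n,z_n]$. For $\omega$--almost every $n$, that point is far enough from $p_n$ and $q_n$ to be moved at most $c$ by every element of $\phi_n(F)$. Thus $\phi_n(F)$ moves all points of the middle third by at most $3c$. Acylindricity gives $|F|\le N$.
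\end{subproof}

Virtually cyclic groups satisfy the ascending chain condition on subgroups, so the claim implies the chain condition of Theorem~\ref{thm:rips}. The tree $T$ is not a line. If it were, $G$ would be an extension of a virtually abelian group by a virtually cyclic group, whereas $G$ contains a non-abelian free group.

So $G$ splits over some $C$ as in Theorem~\ref{thm:rips}. If $C_0$ is finite, then $C$ is virtually cyclic. Otherwise $C_0$ has finite index in $E(g)$ for some loxodromic $g$. Since $C$ normalises $C_0$, Theorem~\ref{thm:osin}.\eqref{item:closure} gives $C\le E(g)$, and again $C$ is virtually cyclic.
\end{proof}

\subsection{From displacement to Lipschitz constants}
For the rest of the section, suppose that $D_0=\sup_\phi D(\phi)$ is finite. Let
\[
\mathcal B=\{\beta\in\Aut(G):|\beta(s)|\le D_0\text{ for all }s\in\Sigma_0\},\qquad K=2(D_0+c+R)+c.
\]

\begin{lemma}\label{lem:lipschitz}
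Every $\beta\in\mathcal B$ is $K$--Lipschitz on $(G,d_X)$.
\end{lemma}

\begin{proof}
It suffices to show that $|\beta(h)|\le K$ whenever $h$ lies in an infinite $H\in\mathcal H$. The subgroup $\beta(H)$ is bounded, by Assumption~\ref{assumpt}.\eqref{item:descend}. Let $z$ be the point provided for it by Lemma~\ref{lem:shift}.\eqref{item:centre}.

Suppose that $d_X(1,z)>D_0+c+R$, and let $w\in[1,z]$ be at distance $D_0+c$ from $1$. The set $\beta(\Sigma_0\cap H)$ has at least $N+1$ elements. Each moves $1$ by at most $D_0$, and hence moves both $w$ and $z$ by at most $c$. As $d_X(w,z)>R$, this contradicts acylindricity. Therefore $d_X(1,z)\le D_0+c+R$, and $|\beta(h)|\le 2d_X(1,z)+c\le K$ for all $h\in H$.
\end{proof}

For each $\phi\in\Aut(G)$, choose $x_\phi\in G$ realising the minimum in $D(\phi)$. Then $\phi=\ad_{x_\phi}\beta$ for some $\beta\in\mathcal B$. Define
\[
\bar\phi\colon G\to G,\qquad \bar\phi(x)=\phi(x)x_\phi=x_\phi\beta(x).
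\]
By Lemma~\ref{lem:lipschitz}, the map $\bar\phi$ is $K$--Lipschitz for $d_X$. It is also \emph{$\phi$--equivariant}, meaning that $\bar\phi(gx)=\phi(g)\bar\phi(x)$. These two properties determine it up to a uniform error.

\begin{lemma}\label{lem:unique}
There is $\mu$ such that, for all $\phi\in\Aut(G)$, every $\phi$--equivariant $K^2$--Lipschitz map $f$ of $(G,d_X)$ is within distance $\mu$ of $\bar\phi$.
\end{lemma}

\begin{proof}
For each $L$, the points moved at most $L$ by every element of $\Sigma_0$ lie in a ball about $1$, of radius $\rho(L)$ say. Indeed, such points are moved a bounded amount by each of two fixed independent loxodromics, so they lie in bounded neighbourhoods of both axes. A $G$--equivariant $L$--Lipschitz map $v$ of $(G,d_X)$ has the form $v(x)=xv(1)$, and $\Sigma_0$ moves $v(1)$ by at most $L$. So $v$ is within $\rho(L)$ of the identity.

Let $\psi=\phi^{-1}$. The maps $\bar\phi\bar\psi$ and $\bar\psi f$ are $G$--equivariant, with Lipschitz constants $K^2$ and $K^3$ respectively. Hence $\bar\phi\bar\psi f$ is within $\rho(K^2)$ of $f$, and within $K\rho(K^3)$ of $\bar\phi$.
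\end{proof}

\subsection{From a quasi-action to an action}
Lemma~\ref{lem:unique} shows that $\phi\mapsto\bar\phi$ is a quasi-action of $\Aut(G)$ on $X$. One could now appeal to Manning's construction \cite[Prop.~4.4]{Man}, as is done in \cite{GHPS}. In our situation the action can be written down directly.

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
By Proposition~\ref{prop:displacement}, $D_0$ is finite. The set $\mathcal T=\mathcal B\cup\ad(\Sigma)$ generates $\Aut(G)$; let $Y$ be the corresponding Cayley graph. The map $\ad\colon X\to Y$ is $1$--Lipschitz, and every vertex $\phi$ is within $1$ of $\ad_{x_\phi}$. It remains to find a Lipschitz coarse left inverse, and we show that $\phi\mapsto x_\phi=\bar\phi(1)$ is one.

Apply Lemma~\ref{lem:unique} to three maps: the composition $\bar\phi\bar\psi$, which is $\phi\psi$--equivariant; left multiplication by $g$, which is $\ad_g$--equivariant; and an element $\beta\in\mathcal B$, which is $\beta$--equivariant. Evaluating at $1$ gives
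\[
d_X(x_{\phi\psi},\bar\phi(x_\psi))\le\mu,\qquad d_X(x_{\ad_g},g)\le\mu,\qquad |x_\beta|\le\mu.
\]
The second inequality says that $\phi\mapsto x_\phi$ is a coarse left inverse of $\ad$. The last two give $|x_\psi|\le\mu+1$ for all $\psi\in\mathcal T$. The first then gives $d_X(x_{\phi\psi},x_\phi)\le\mu+K(\mu+1)$ for all $\phi\in\Aut(G)$ and $\psi\in\mathcal T$, as required.
\end{proof}

\section{Acylindrical hyperbolicity of automorphism groups}\label{sec:acyl}

The main result of this section is the following.

\begin{theorem}\label{thm:aut}
If $G$ satisfies Assumption~\ref{assumpt}, then $\Aut(G)$ is acylindrically hyperbolic.
\end{theorem}

\subsection{Finding a WPD element}

\begin{proposition}\label{prop:wpd}
Let $\Lambda$ act on a hyperbolic space $Y$. Let $\Gamma$ be a finitely generated normal subgroup that has finite centraliser in $\Lambda$ and acts acylindrically and non-elementarily. Then some element of $\Gamma$ is WPD for the action of $\Lambda$. In particular, $\Lambda$ is acylindrically hyperbolic.
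\end{proposition}

\begin{proof}
Let $c$ be given by Lemma~\ref{lem:shift} for $Y$, and let $m$ and $\lambda$ be given by Lemma~\ref{lem:commute}. Fix a basepoint $y\in Y$, independent loxodromics $a,b\in\Gamma$, and a finite generating set $A\ni1$ of $\Gamma$. Let $f_1,\dots,f_r$ be a maximal pairwise independent subfamily of
\[
\mathcal F=\{sas^{-1},\,sbs^{-1}:s\in A\}.
\]
By Theorem~\ref{thm:osin}.\eqref{item:closure}, we have $r\ge2$, and there is $M\ge1$ such that the $M$th power of each element of $\mathcal F$ lies in some $\langle f_j^m\rangle$.

\textbf{A finite centraliser:} Let $Z$ be the centraliser of $\{f_1^m,\dots,f_r^m\}$ in $\Lambda$. Take $u\in Z$ and $s\in A$, and write $s'=usu^{-1}\in\Gamma$. Since $u$ commutes with both $a^M$ and $sa^Ms^{-1}$, we have $s'a^Ms'^{-1}=sa^Ms^{-1}$. So $s^{-1}s'$ lies in the subgroup $E(a)$ of $\Gamma$, and similarly it lies in $E(b)$. As $E(a)\cap E(b)$ is finite, conjugation by $Z$ induces only finitely many automorphisms of $\Gamma$. The centraliser of $\Gamma$ is finite, so $Z$ is finite.

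\textbf{The element $g$:} Let $n$ be a positive multiple of $m$, to be chosen shortly. Set $p_0=1$ and $p_j=f_1^n\cdots f_j^n$ for $1\le j\le r$, and let $g=p_r$. Extend to all $j\in\mathbb Z$ by $p_{j+r}=gp_j$.

With the indices of the $f_j$ taken modulo $r$, the distance from $p_{j-1}y$ to $p_jy$ is $d(y,f_j^ny)$, which tends to infinity with $n$. The Gromov product of $p_{j-1}y$ and $p_{j+1}y$ at $p_jy$ equals that of $f_j^{-n}y$ and $f_{j+1}^ny$ at $y$, which is bounded independently of $n$. The local-to-global principle for broken geodesics therefore provides a constant $C$, independent of $n$, such that the following holds for all large $n$: the element $g$ is loxodromic, and every geodesic $[p_iy,p_ky]$ passes within $C$ of $p_jy$ for $i\le j\le k$. Let
\[
\kappa=2C+2c+1,\qquad \eps_0=\max\{\kappa,d(y,f_1y),\dots,d(y,f_ry)\}.
\]
Fix such an $n$, large enough that $d(y,f_j^ny)\ge\lambda(\eps_0+1)$ for all $j$.

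\begin{claim*}
If $u\in\Lambda$ moves each of $p_0y,\dots,p_ry$ by at most $\kappa$, then $u\in Z$.
\end{claim*}

\begin{subproof}
For $1\le j\le r$, the element $p_{j-1}f_jp_{j-1}^{-1}$ moves both $p_{j-1}y$ and $p_jy$ by $d(y,f_jy)$. By Lemma~\ref{lem:commute}, $u$ commutes with $p_{j-1}f_j^mp_{j-1}^{-1}$. Suppose inductively that $u$ commutes with $f_i^m$ for all $i<j$. Since $m$ divides $n$, it commutes with $p_{j-1}$, and hence with $f_j^m$.
\end{subproof}

\textbf{Checking WPD:} Let $\eps>0$. The geodesic $\gamma=[g^{-k}y,g^ky]$ contains points $\gamma(t_j)$ within $C$ of $p_jy$, for $0\le j\le r$. Take $k$ so large that these are at least $2\eps+c$ from the endpoints of $\gamma$. Let $\Omega$ be the set of elements of $\Lambda$ that move both endpoints by at most $\eps$.

Each element of $\Omega$ has a shift in $[-\eps-c,\eps+c]$. If $u,u'\in\Omega$ have shifts differing by at most $1$, then $d(u\gamma(t_j),u'\gamma(t_j))\le2c+1$. So $u^{-1}u'$ moves each of $p_0y,\dots,p_ry$ by at most $\kappa$, and it lies in $Z$ by the claim. Thus $\Omega$ is contained in finitely many cosets of the finite group $Z$, and $g$ is WPD.
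\end{proof}

\begin{corollary}\label{cor:criterion}
Let $G$ be finitely generated, and let $\Aut(G)$ act on a hyperbolic space. If the action of $G$ induced by $\ad$ is acylindrical and non-elementary, then $\Aut(G)$ is acylindrically hyperbolic.
\end{corollary}

\begin{proof}
The centre $Z(G)$ is finite. An automorphism that centralises $\Inn(G)$ sends each generator $s$ into $sZ(G)$, so there are only finitely many of them. Apply Proposition~\ref{prop:wpd} with $\Gamma=\Inn(G)$.
\end{proof}

\subsection{Groups that split}
The next proposition follows the approach of \cite{Gen19,GH,JMS}. We need three published results.
\begin{itemize}
\item If $G$ is finitely generated and has infinitely many ends, or is one-ended and hyperbolic, then $\Aut(G)$ is acylindrically hyperbolic \cite[Thm~1.1]{GH}, \cite{Gen19}.
\item A finitely presented group $G$ has a JSJ tree over virtually cyclic subgroups, and its deformation space is $\Aut(G)$--invariant. A vertex group that is not elliptic in every splitting of $G$ over a virtually cyclic subgroup is either slender, or maps onto the fundamental group of a compact hyperbolic $2$--orbifold with slender kernel \cite[Thms~2.16 and~6.5]{GL17}. Here \emph{slender} means that all subgroups are finitely generated.
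\item Let $T$ be a $G$--tree with two-ended edge stabilisers. A \emph{cylinder} is the subtree formed by all edges whose stabilisers lie in a given commensurability class. The \emph{tree of cylinders} $T_c$ has a vertex for each cylinder and for each vertex of $T$ lying in at least two cylinders, with edges given by inclusion. Up to equivariant isomorphism, $T_c$ depends only on the deformation space of $T$ \cite[Thm~1]{GL11}.
\end{itemize}

\begin{proposition}\label{prop:split}
Let $G$ be finitely presented and acylindrically hyperbolic. If $G$ splits over a virtually cyclic subgroup, then $\Aut(G)$ is acylindrically hyperbolic.
\end{proposition}

\begin{proof}
By the first result above, we may assume that $G$ is one-ended and not hyperbolic. Let $T$ be a minimal JSJ tree over virtually cyclic subgroups. Its edge stabilisers are two-ended.

Suppose that $T$ is a point. The group $G$ splits and is not slender, so it maps onto a hyperbolic $2$--orbifold group with slender kernel. The kernel is finite by Theorem~\ref{thm:osin}.\eqref{item:normal}, since non-elementary subgroups contain non-abelian free groups. This makes $G$ hyperbolic, a contradiction. So $G$ fixes no vertex of $T$. It preserves no cylinder either, because it would then commensurate a two-ended subgroup, contrary to Theorem~\ref{thm:osin}.\eqref{item:normal}. Hence $G$ has no fixed point in $T_c$. Let $Y$ be the minimal invariant subtree of $T_c$.

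A segment of length $5$ in $T_c$ contains consecutive vertices $x,P,x',P',x''$, where $P$ and $P'$ are distinct cylinders. Its pointwise stabiliser fixes an edge of $P$ and an edge of $P'$, so it is a finite subgroup of an edge stabiliser of $T$. There are finitely many orbits of edges, so such subgroups have bounded order. An element that moves both ends of a long segment of $T_c$ by at most $\eps$ sends a central subsegment of length $5$ to one of at most $2\eps+1$ segments. The action on $Y$ is therefore acylindrical, and it is non-elementary by Theorem~\ref{thm:osin}.\eqref{item:trichotomy}.

Since $T_c$ is canonical, each $\phi\in\Aut(G)$ gives a $\phi$--equivariant isometry of $Y$. This isometry is unique, because an isometry that commutes with a minimal non-elementary action on a tree is trivial \cite[Lem.~2.1]{GH}. We obtain an action of $\Aut(G)$ on $Y$ in which $\ad_g$ acts as $g$, and Corollary~\ref{cor:criterion} applies.
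\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
If $G$ splits over a virtually cyclic subgroup, apply Proposition~\ref{prop:split}. Otherwise, let $Y$ be given by Theorem~\ref{thm:descent}. It is $G$--equivariantly quasi-isometric to $X$. So $Y$ is hyperbolic and the action of $G$ on it is acylindrical and non-elementary. Apply Corollary~\ref{cor:criterion}.
\end{proof}

\section{Application to hierarchically hyperbolic groups}\label{sec:HHG}

We refer to \cite{BHS2} for hierarchically hyperbolic spaces, and use the conventions of \cite[\S\S6--7]{GHPS}. A \emph{$G$--HHS structure} is a hierarchically hyperbolic structure $\s$ on $(G,d_G)$, where $d_G$ is a word metric, that satisfies two conditions. First, it is $G$--equivariant, so that $d_{gV}(gx,gy)=d_V(x,y)$. Second, there is $B$ such that every bounded $\C V$ has diameter at most $B$. We take structures to be normalised, meaning that the projections $\pi_V$ are uniformly coarsely surjective, and we write $S$ for the $\nest$--maximal domain. The structure has \emph{unbounded products} if every $V\ne S$ with $\C V$ unbounded is orthogonal to some $W$ with $\C W$ unbounded.

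\begin{theorem}\label{thm:ABD}
Every HHG $G$ is finitely presented and has a $G$--HHS structure with unbounded products. For this structure, $G$ acts acylindrically on $\C S$, and an element is loxodromic on $\C S$ if and only if it is Morse in $G$.
\end{theorem}

Finite presentability is \cite[Cor.~7.5]{BHS2} and acylindricity is \cite[Thm~14.3]{BHS1}. The remaining statements are \cite[Cors~3.8 and~6.2]{ABD}; see also \cite[\S7.1]{GHPS}.

\subsection{Coning off finitely many subgroups}
A description like the following one appears in the proof of \cite[Thm~5.1]{ABD}. We give an argument that does not need $\Stab(U)$ to act coboundedly on the product region of $U$.

\begin{proposition}\label{prop:cone}
Let $\s$ be a $G$--HHS structure with unbounded products, and let $\Sigma_0$ be a finite generating set of $G$. There is a finite set $\V\subset\s\smallsetminus\{S\}$ such that $\pi_S$ is a quasi-isometry to $\C S$ from the Cayley graph $X$ of $G$ with respect to $\Sigma_0\cup\bigcup_{V\in\V}\Stab(V)$.
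\end{proposition}

\begin{proof}
Let $\U$ be the set of domains that are nested in some $V\ne S$ with $\C V$ unbounded. Let $d^\U$ be the factored metric on $G$, obtained by adding an edge between any two points in a common parallel copy of $F_U$, for $U\in\U$. By \cite[Prop.~2.4]{BHSasdim}, $(G,d^\U)$ is hierarchically hyperbolic with index set $\s\smallsetminus\U$. Apart from $S$, these domains have hyperbolic spaces of diameter at most $B$. The distance formula \cite[Thm~4.5]{BHS2} therefore shows that $\pi_S\colon(G,d^\U)\to\C S$ is a quasi-isometry.

For $V\neq S$, the group $\Stab(V)$ preserves the bounded set $\rho^V_S\subset\C S$. So $\pi_S\colon X\to\C S$ is coarsely Lipschitz for any finite $\V$. It thus suffices to choose $\V$ so that the parallel copies of the $F_U$, for $U\in\U$, are uniformly bounded in $X$.

\textbf{Product regions:} Write $(f,e)$ for the point of $G$ determined by $f\in F_U$ and $e\in E_U$. By the construction of standard product regions \cite[\S5]{BHS2}, there is a constant $\alpha$ such that the following hold for all $U$.
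\begin{enumerate}
\item[(a)] Each slice $\{f\}\times E_U$ is $\alpha$--coarsely connected.
\item[(b)] If $V$ is not orthogonal to $U$, then $d_V((f,e),(f,e_1))\le\alpha$.
\item[(c)] If $V\bot U$, then changing $f$ changes $d_V((f,e),(f,e_1))$ by at most $\alpha$.
\end{enumerate}
If $U\in\U$, then $U$ is orthogonal to a domain with unbounded hyperbolic space, so the slices in (a) are unbounded.

Let $\theta_u$ be the function from the uniqueness axiom. Fix $J>0$ larger than the threshold of the distance formula, and let $r_0=\theta_u(J+\alpha)+\alpha$. Projections are uniformly coarsely Lipschitz, so there is $J'$ such that $d_G(x,y)\le r_0$ implies $d_V(x,y)<J'$ for all $V$. Let $r_1=\max\{r_0,\theta_u(J'+\alpha)\}$.

\textbf{Visible domains:} Say that a domain $V\ne S$ is \emph{visible from} $x\in G$ if there is $y\in G$ with $d_G(x,y)\le r_1$ and $d_V(x,y)\ge J$. Let $\V$ be the set of domains visible from $1$. It is finite, by the distance formula and finiteness of balls in $G$. By equivariance, $V$ is visible from $x$ if and only if $x^{-1}V\in\V$.

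\begin{claim*}
If $U\in\U$, then any two points $x=(f,e)$ and $x'=(f',e)$ have a common visible domain.
\end{claim*}

\begin{subproof}
The slice $\{f\}\times E_U$ is unbounded and $\alpha$--coarsely connected, so it contains a point $y=(f,e_1)$ with $\theta_u(J+\alpha)\le d_G(x,y)\le r_0$. By the uniqueness axiom, $d_V(x,y)\ge J+\alpha$ for some $V$. By (b) we have $V\bot U$, and in particular $V\ne S$. Thus $V$ is visible from $x$.

Let $y'=(f',e_1)$. By (b) and (c), we have $d_W(x',y')<J'+\alpha$ for every domain $W$, so $d_G(x',y')\le r_1$. By (c) again, $d_V(x',y')\ge J$. Thus $V$ is visible from $x'$.
\end{subproof}

For $x$, $x'$ and $V$ as in the claim, the element $x^{-1}x'$ sends $x'^{-1}V\in\V$ to $x^{-1}V\in\V$. The elements sending one given member of $\V$ to another form a coset of the stabiliser of the former. So $x^{-1}x'$ lies in a fixed finite union of cosets of the subgroups $\Stab(V')$ with $V'\in\V$. This union is bounded in $X$, which gives the required uniform bound on $d_X(x,x')$.
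\end{proof}

\begin{corollary}\label{cor:HHG}
Every acylindrically hyperbolic HHG satisfies Assumption~\ref{assumpt}, with $X$ equivariantly quasi-isometric to $\C S$.
\end{corollary}

\begin{proof}
Take the structure from Theorem~\ref{thm:ABD} and the graph $X$ from Proposition~\ref{prop:cone}. Then $G$ is finitely presented and acts acylindrically on the hyperbolic graph $X$. Acylindrically hyperbolic groups contain Morse elements \cite{Sis}, so the action has unbounded orbits and is therefore non-elementary.

For well-behaved HHGs, descent of automorphisms is a special case of \cite[Thm~1]{GHPS}. In general, automorphisms preserve the set of Morse elements, which is the set of loxodromic elements. So for $V\in\V$ and $\phi\in\Aut(G)$, the group $\phi(\Stab(V))$ contains no loxodromic. It is bounded in $X$ by Theorem~\ref{thm:osin}.\eqref{item:trichotomy}, which gives Assumption~\ref{assumpt}.\eqref{item:descend}.
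\end{proof}

Theorem~\ref{thmint:descent} now follows from Theorem~\ref{thm:descent}.

\begin{proof}[Proof of Theorem~\ref{thmint:aut}]
The first statement follows from Corollary~\ref{cor:HHG} and Theorem~\ref{thm:aut}. For the second, which is argued as in \cite[Thm~1.5]{Gen19}, let $G$ be normal in $\Lambda$, with centraliser $Z$. If $\Lambda$ acts acylindrically and non-elementarily on a hyperbolic space, then $G$ is non-elementary by Theorem~\ref{thm:osin}.\eqref{item:normal}, so $Z$ is finite.

Conversely, suppose that $Z$ is finite, and fix a non-elementary acylindrical action of $\Aut(G)$. The conjugation map $\Lambda\to\Aut(G)$ has kernel $Z$. Its image contains $\Inn(G)$, which is non-elementary by Theorem~\ref{thm:osin}.\eqref{item:normal}. So the induced action of $\Lambda$ is acylindrical and non-elementary.
\end{proof}

\subsection{Twisted conjugacy}
We need the following well-known decomposition.

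\begin{lemma}\label{lem:special}
Every compact special group $G$ has a finite-index subgroup $\mathbb Z^k\times G_1\times\dots\times G_r$, where the $G_i$ are torsion-free acylindrically hyperbolic HHGs.
\end{lemma}

\begin{proof}
By \cite{HW}, $G$ embeds in a right-angled Artin group $A$ so as to act cocompactly on a convex subcomplex $Q$ of the universal cover of the Salvetti complex. Take $A$ of minimal rank. Then $G$ lies in no proper parabolic subgroup, as otherwise we could replace $Q$ by its gate in the corresponding subcomplex.

Write $A=\prod A_i$ with each $A_i$ irreducible. By convexity, $Q=\prod Q_i$. Vertices of $Q$ are elements of $A$, so two vertices in the same $G$--orbit and in the same parallel copy of $Q_i$ differ by an element of $G_i=G\cap A_i$. Thus $G_i$ acts cocompactly on $Q_i$, and $\prod G_i$ has finite index in $G$. Each $G_i$ is compact special, so it is an HHG \cite{BHS1,BHS2}.

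The projection of $G$ to $A_i$ lies in no proper parabolic subgroup, so it is cyclic or acylindrically hyperbolic \cite[Thm~2.12]{MO}. The same then holds for its finite-index subgroup $G_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmint:twisted}]
Suppose first that $G$ has a non-zero $\Aut(G)$--invariant homogeneous quasimorphism $q$, of defect $\Delta$. As observed in \cite{FIMSW}, we then have $|q(xg\phi(x)^{-1})-q(g)|\le2\Delta$ for all $x,g\in G$ and $\phi\in\Aut(G)$. Since $q$ is unbounded, there are infinitely many $\phi$--twisted conjugacy classes. It remains to construct $q$.

By \cite[Thm~5.1]{FFW}, such a quasimorphism exists whenever $\Inn(G)$ is infinite and $\Aut(G)$ is acylindrically hyperbolic. With Theorem~\ref{thmint:aut}, this deals with acylindrically hyperbolic HHGs.

Now let $G$ be virtually compact special and not virtually abelian. It has a finite-index subgroup as in Lemma~\ref{lem:special}, with $r\ge1$. Inside that subgroup, choose a finite-index subgroup $C$ that is characteristic in $G$. By Theorem~\ref{thm:osin} and torsion-freeness, a non-trivial normal subgroup of a finite-index subgroup of $G_i$ has trivial centraliser in $G_i$. So the centre of $C$ is $C\cap\mathbb Z^k$, and $\bar C=C/Z(C)$ is a finite-index subgroup of $G_1\times\dots\times G_r$.

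For the same reason, the centraliser in $\bar C$ of a normal subgroup $P$ of $\bar C$ is $\bar C\cap\prod_{i\in I}G_i$, where $I$ indexes the factors to which $P$ projects trivially. The subgroups $L_i=\bar C\cap G_i$ are therefore exactly the minimal non-trivial centralisers of normal subgroups, and $\Aut(\bar C)$ permutes them.

Each $L_i$ has finite index in $G_i$, so it is an acylindrically hyperbolic HHG. It thus has a non-zero $\Aut(L_i)$--invariant homogeneous quasimorphism $q_i$. Choose these so that they correspond under isomorphisms between the $L_i$. Then $\sum q_i$ is an $\Aut(\bar C)$--invariant quasimorphism on $\prod L_i$. Pulling back, we get a non-zero $\Aut(G)$--invariant homogeneous quasimorphism $q_0$ on a characteristic subgroup $L\le G$, of finite index $n$ say.

Finally, let $T$ be a transversal for $L$ in $G$, and let $\bar g\in T$ represent $Lg$. The transfer
\[
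g\;\mapsto\;\frac1n\sum_{t\in T}q_0\big(tg\,\overline{tg}^{\,-1}\big)
\]
is a quasimorphism on $G$. It extends $q_0$, because $q_0$ is invariant under conjugation by $G$. Its homogenisation $q$ satisfies $q(g)=q_0(g^n)/n$, so $q$ is non-zero and $\Aut(G)$--invariant.
\end{proof}

\end{document}
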